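\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{rem}[theor]{Remark}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\PP{\mathbb P}\def\TT{\mathbb T}
\def\FF{\mathbb F}\def\CO{\mathcal O}\def\CE{\mathcal E}\def\CD{\mathcal D}
\def\CP{\mathcal P}\def\CS{\mathcal S}\def\CZ{\mathcal Z}
\def\RG{\mathrm R\Gamma}\def\R{\mathrm R}\def\RHom{\mathrm{RHom}}
\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}\def\Sym{\mathrm{Sym}}
\def\CH{\mathrm{CH}}\def\ch{\mathrm{ch}}\def\Td{\mathrm{Td}}
\def\Div{\mathrm{Div}}\def\Pic{\mathrm{Pic}}\def\Ind{\mathrm{Ind}}
\def\vir{\mathrm{vir}}\def\rk{\mathrm{rk}}
\title{Symplectic automorphisms of finite order\\ and zero-cycles on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
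\begin{document}
\maketitle

\begin{abstract}
We prove that an automorphism of finite order of a smooth projective complex surface, which fixes every holomorphic $2$-form, acts trivially on the Albanese kernel. This is predicted by the generalised Bloch conjecture. No assumption is made on the Kodaira dimension, the geometric genus or the irregularity. The proof combines the equivariant Riemann-Roch formula with a vanishing theorem on moduli spaces of equivariant sheaves.
\end{abstract}

\section{Introduction}

The purpose of this article is to prove Bloch's conjecture for symplectic automorphisms of finite order. Let $X$ be a smooth connected projective surface over $\C$. Write $T(X)$ for the kernel of the Albanese map on the group $\CH_0(X)_0$ of zero-cycles of degree $0$. Bloch \cite{Bl} conjectured that the action of a correspondence on $T(X)$ is determined by its action on $H^0(X,K_X)$. An automorphism is called {\it symplectic} if it acts trivially on $H^0(X,K_X)$, and it should then act trivially on $T(X)$.

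For K3 surfaces and finite order, this was shown by Voisin \cite{Vo} and Huybrechts \cite{Hu}. It is now known for all automorphisms of surfaces with trivial canonical bundle (see \cite{CL}, \cite{CLZ} and the references there). Du and Liu treated most elliptic surfaces \cite{DL1} and, under additional conditions, surfaces with a genus two fibration \cite{DL2}. When $p_g(X)=0$, the recent preprint \cite{OAI} proves that $T(X)=0$; it also discusses earlier work on that case. For surfaces of general type with $p_g>0$, we know of results only for special families. We shall prove

\begin{theor}\label{main}
A symplectic automorphism of finite order of $X$ acts trivially on $T(X)$.
\end{theor}

\begin{cor}\label{cor}
{\rm (1)} Let a finite group $G$ act on $X$ and let $Y$ be a resolution of $X/G$. If $p_g(X)=p_g(Y)$, then $T(X)\simeq T(Y)$ and the transcendental motives $t_2(X)$ and $t_2(Y)$ are isomorphic.

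{\rm (2)} If $X$ is of general type, every symplectic automorphism acts trivially on $T(X)$. If it also fixes the holomorphic $1$-forms, it acts trivially on $\CH_0(X)_0$.
\end{cor}

Here is the proof in outline. One may assume that the automorphism generates a group $G$ of prime order $n$. Tensoring by characters of $G$ gives an action of $\mu_n$ on a moduli space of $G$-equivariant sheaves of rank $n$ with fixed determinant. The fixed points are sheaves of rank one on $X$. Their determinants run through a translate of the kernel of the norm, which is unobstructed precisely because $G$ is symplectic. We show that certain complexes on the moduli space have no cohomology at all. The fixed point formula then gives relations in the Chow rings of the powers of $X$. If $G$ acted non-trivially on $T(X)$, the terms of these relations which involve diagonals could be removed. On a suitable blow-up of $X$, what remains is a sum of positive numbers.

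\begin{rem}\rm
Several ingredients appear in \cite{OAI}: fixing the determinant in the derived sense, running the recursion of \cite{EGL} in Chow groups with copies of $X$ left unintegrated, and testing the resulting relation on a blow-up. There one localises with respect to a torus, and the fixed loci retain an obstruction $H^2(\CO_X)$ when $p_g>0$. We localise with respect to a finite group, whose fixed loci are of the kind found by Narasimhan and Ramanan on curves \cite{NR}. Vanishing for reasons of degree is then unavailable. It is replaced by Theorem \ref{van}, a relative of Arinkin's theorem on compactified Jacobians \cite{Ar}, which we prove with Hecke modifications as in geometric class field theory. The main theorem of \cite{OAI} is not used. Our method says nothing about automorphisms of infinite order.
\end{rem}

Section \ref{secloc} recalls two localisation theorems. Section \ref{secmod} introduces the moduli spaces and section \ref{secvan} proves the vanishing theorem. Section \ref{secint} contains an interpolation lemma. Theorem \ref{main} is proven in section \ref{secproof}, and section \ref{secex} gives some examples.

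\section{Two localisation theorems}\label{secloc}

Chow groups have complex coefficients from now on. Moduli spaces, fibres, zero loci and fixed loci are derived, and so are all operations on complexes. A derived scheme is {\it quasi-smooth} if its tangent complex $\TT$ is perfect in degrees $[0,1]$. We often use Nakayama's lemma: a coherent complex bounded above vanishes if its fibres at closed points do.

For a complex of bundles $V=[V^0\to V^1]$, let $\PP(V)$ be the zero locus of $\CO(-1)\to V^1$ in the bundle of lines in $V^0$. The Koszul complex computes the direct image of $\CO_{\PP(V)}$. If $\rk\,V=0$, it is the structure sheaf of the zero locus of the determinant. If $V^0\to V^1$ resolves a twist of the ideal of a subscheme $Z$ of codimension two, it is $\CO_Z$.

\begin{theor}[Halpern-Leistner]\label{BB}
Let a torus act on a quasi-smooth $Q$, which is equivariantly projective over an affine base with trivial action. Fix a one-parameter subgroup. Let $Q_i$ be the components of its fixed locus and let $\TT^\pm$ be the parts of $\TT|_{Q_i}$ of positive and negative weight. If $\CE$ is an equivariant perfect complex, each weight space of $\RG(Q,\CE)$ has a finite filtration, whose associated graded is the same weight space of
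$$\bigoplus_i\RG\big(Q_i,\CE\otimes\det\TT^+\otimes\Sym(\TT^+\oplus(\TT^-)^\vee)\big)[-\rk\,\TT^+].$$
\end{theor}

This is the filtration behind the virtual localisation formula of \cite[\S5]{HL1} and \cite{HL2}. One filters by supports in the Bia\l ynicki-Birula strata. Local cohomology along a stratum contributes $\det\TT^+\otimes\Sym\,\TT^+$, and the functions on it contribute $\Sym(\TT^-)^\vee$.

Now fix a generator of $\mu_n$. For an equivariant complex on a space with trivial action, write $\ch_\mu(\CE)=\sum_\zeta\zeta\,\ch(\CE_\zeta)$, where the $\CE_\zeta$ are the eigenspaces of the generator.

\begin{theor}\label{LRR}
Let $Q$ be a quasi-smooth $\mu_n$-scheme with an equivariant closed immersion into a smooth projective variety. Let $Q^\mu$ be its fixed locus and $N$ the moving part of $\TT|_{Q^\mu}$. Let $Y$ be smooth and projective, with trivial action, and let $\pi$ denote projection to $Y$. For an equivariant perfect complex $\CE$ on $Q\times Y$, we have in $\CH^\bullet(Y)$
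$$\ch_\mu(\R\pi_*\CE)=\pi_*\Big(\frac{\ch_\mu(\CE)\,\Td(\TT_{Q^\mu})}{\ch_\mu(\Lambda_{-1}N^\vee)}\cap[Q^\mu\times Y]^\vir\Big).$$
\end{theor}
\begin{proof}
For smooth $Q$ this is Thomason's formula \cite[Th.~3.5]{Th} followed by Riemann-Roch; see \cite[Th.~4.1]{MR}. In general, apply that case to the ambient variety $M$ and the direct image of $\CE$. The derived scheme $Q\times_MM^\mu$ has the same underlying scheme as $Q^\mu$. The normal cone of this scheme in $M^\mu$ lies in the invariant part of the normal bundle of $Q$ in $M$. If $N'$ is the moving part of that bundle, the excess formula gives $[\CO_{Q\times_MM^\mu}]=[\CO_{Q^\mu}]\cdot\Lambda_{-1}N'^\vee$. We have $[N]=[N_{M^\mu/M}]-[N']$, and we conclude by the virtual Riemann-Roch theorem \cite{FG}.
\end{proof}

\section{Moduli of equivariant sheaves}\label{secmod}

Let a group $G$ of prime order $n$ act faithfully on a smooth projective surface $X_0$. The action need not be symplectic until section \ref{secproof}.

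{\bf Preparation of the surface.} By blowing up fixed points, we arrange that $B^2<0$ for every curve $B\subset X_0^G$. Next blow up one free orbit, with exceptional divisor $\mathcal X$, and let $L$ be the pull-back of an invariant ample class. For $c$ large, $L-c\mathcal X$ has negative degree against some ample class. It has positive degree against the ample class $L-t\mathcal X$ for $t>0$ small. Taking multiples, we may thus assume that $X_0$ carries divisors $H$ and $A_1$, pulled back from Cartier divisors on $X_0/G$, such that
\begin{center}
$H$ and $H-A_1$ are ample, $\ A_1\cdot H>0$, \ and $A_1\cdot H'<0$ for some ample $H'$.
\end{center}
In the sequel $X$ is the blow-up of $X_0$ in any finite number of free orbits, and $X^\circ=X\setminus X^G$. Divisors are pulled back to $X$ without change of notation.

Consider the stack of triples $(T,y,\iota)$, where $T$ is a $G$-sheaf of finite length with $H^0(T)\simeq\C[G]$, $y\in X$, and $\iota$ is a line in $\Hom(\CO_y,T)$. Take the closure of the locus $y\in X^\circ$, which is $X^\circ\times B\mathbb G_m$, and let $\CS$ be its functorial resolution of singularities. The stack $\CS$ is smooth of finite type, and projective over the stack of sheaves $T$. The line bundle $\omega_{\CS/X}^{-1}$ is trivial over $X^\circ$. Hence some power $\mathfrak a$ of the ideal of $X^G$ multiplies it into $\CO_\CS$. This is a local matter near $X^G$, so the power is independent of $X$. Fix a divisor $H_0$ on $X_0$ such that $\mathfrak a(H_0)$ is globally generated.

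Put $D_0=mH$, $A=mA_1$ and $\beta=nD_0$. For $m$ beyond a bound {\it independent of $X$}, we have:
\begin{itemize}
\item[(a)] $H^0(C,\CO_C(nA+H_0))=0$ for every effective divisor $C$ numerically equivalent to $\beta$;
\item[(b)] $(D_0-A)\cdot B>g(B)$ for every fixed curve $B$;
\item[(c)] $H^1(X,\beta)=H^2(X,\beta)=0$ and $D_0\cdot H>K_X\cdot H$.
\end{itemize}
For (a), note that $nA+H_0$ has negative degree against $H'$ and that $C-nA-H_0$ is nef and big, and apply Kawamata-Viehweg vanishing.

{\bf The moduli spaces.} A subscript $G$ on $\RHom$ or $\chi$ denotes invariants. Numerical classes of $G$-sheaves are taken with respect to $\chi_G$. We write $\Ind\,F=\bigoplus_gg^*F$.

Let $W$ be a $G$-vector bundle and $v$ a numerical class of rank $0$. Let $P(W,v)$ be the moduli space of torsion-free $G$-sheaves $E$ with an equivariant injection $W\to E$, such that $F=E/W$ has class $v$. The sheaf $F$ is zero or pure of dimension one. Let $\FF$ be the universal $F$. The tangent complex is $\RHom_G(F,E)[1]$, and $\Hom(F,E)=0$, so $P(W,v)$ is quasi-smooth. Put
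$$e(W,v)=-\chi_G(v,W).$$
The determinant of a two-term resolution of $\FF$ defines a morphism
$$f:P(W,v)\to\Div$$
to the derived scheme of $G$-invariant effective divisors (see \cite{STV} for derived determinants). It is additive in exact sequences. If $C$ is the divisor of $F$, then $W\subset E\subset W(C)$. This embeds the underlying scheme as a closed subscheme of a relative Quot scheme, so $f$ is projective. Determinants of cohomology provide ample line bundles on the derived spaces.

If $W$ is a line bundle, then $E=I_Z\otimes W(C)$. The fibre $P_C=f^{-1}(C)$ is then the zero locus of the equation of $C$, viewed as a section of the bundle $H^0(\CO_Z(C))^G$ on a smooth scheme $\mathcal H$. Here $\mathcal H$ is a union of components of the $G$-fixed locus of a Hilbert scheme of points.

\section{A vanishing theorem}\label{secvan}

Call a class {\it balanced} if it is numerically equal to $\Ind\,F_0$, for some $F_0\in K_0(X)$ of rank $0$ with $c_1(F_0)=D_0$. Let $R$ be a $G$-sheaf, zero or pure of dimension one, such that $v+[R]$ is balanced. Only $R=0$ is needed later, but the induction requires the general case. Define
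$$\ell_R=\det\RG(\FF(A))^{-1}\otimes\det\RG(\FF)\otimes\det\RHom_G(R,\FF)^{-1}.$$
For perfect complexes $M_1,\dots,M_r$ on $X$, consider
\begin{equation}\label{adm}
\CE=\ell_R\otimes\bigotimes_{i=1}^r\RG(\FF\otimes M_i).
\end{equation}
Scalar automorphisms of $\FF$ act on $\CE$ with weight $w=r-A\cdot c_1(v)-\chi_G(R,v)$. A complex is {\it admissible of weight $w$} if it is obtained from complexes (\ref{adm}) of this weight by shifts, cones and direct summands.

\begin{theor}\label{van}
If $v\ne0$ and $\CE$ is admissible of weight $w<e(W,v)$, then $\R f_*\CE=0$.
\end{theor}

We argue by induction on the degree of $c_1(v)$ against an ample divisor of $X$. In the next two lemmata the theorem is assumed in smaller degrees, for all $W$ and $R$.

\begin{lemma}\label{change}
Let $\CE$ be as in {\rm(\ref{adm})}, with $w<e(W,v)$, and let $W'$ be a $G$-bundle with $e(W',v)>0$. If $w>0$, then $\R f_*\CE=0$. If $w\le0$, then locally on $\Div$ the complex $\R f_*\CE$ is the direct image of an admissible complex of weight $0$ on $P(W',v)$.
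\end{lemma}
\begin{proof}
Let $(W_1,W_2)$ be $(W,W')$ in either order. The torus $\mathbb G_m^2$ scales the summands and acts on $P(W_1\oplus W_2,v)$, where (\ref{adm}) defines an equivariant complex. We apply Theorem \ref{BB} over an affine open subset of $\Div$, with the subgroup which scales $W_1$. The fixed locus is the union of the $P(W_1,v_1)\times P(W_2,v_2)$ with $v_1+v_2=v$, and
$$\TT^+=\RHom_G(F_2,E_1)[1],\qquad(\TT^-)^\vee=\RHom_G(E_2,F_1\otimes K_X)[1].$$
The complex $\TT^+$ is an extension of $\RHom_G(F_2,F_1)[1]$ by $U=\RHom_G(F_2,W_1)[1]$, and $U$ has rank $e(W_1,v_2)$.

Fix a point of $P(W_2,v_2)$. Up to a constant line, $\ell_R\otimes\det\TT^+$ restricts to $\ell_{R\oplus F_2}$ on $P(W_1,v_1)$. The graded terms of Theorem \ref{BB} are therefore filtered by admissible complexes relative to $R\oplus F_2$. Consider one of weight $w_1$, containing $a\ge0$ factors $U$. The first $\mathbb G_m$ acts on it with weight
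$$t=w_1+e(W_1,v_2)+a.$$
If $t<e(W_1,v)$, then $w_1<e(W_1,v_1)$. This is impossible for $v_1=0$, where both sides are zero. For $v_1,v_2\ne0$ the term has no direct image, by induction and Nakayama's lemma. So in weights $t<e(W_1,v)$ only $v_2=0$ contributes. Its contribution is
$$\bigoplus_{b\ge0}\R f_*\big(\CE\otimes\Sym^b(\RHom_G(\FF,W_2)[1])^\vee\big)\qquad\text{from }P(W_1,v),$$
and the second $\mathbb G_m$ acts on the $b$-th summand with weight $-b$.

Now take the weight space on which $W$ has weight $w$ and $W'$ has weight $0$. The above applies in both orders. For $W_1=W$ we get $\R f_*\CE$ on $P(W,v)$. For $W_1=W'$ we get the summand $b=-w$ on $P(W',v)$, or zero if $w>0$.
\end{proof}

Taking $W'=W$, we obtain the theorem for $w>0$ in the degree under consideration.

\begin{lemma}\label{hecke}
Let $W$ be a line bundle with $e(W,v)>0$, and let $C$ be a divisor whose support is not contained in $X^G$. Then $\RG(P_C,\CE)=0$ for every admissible $\CE$ of weight $0$.
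\end{lemma}
\begin{proof}
By Nakayama's lemma on $X^r$, we may assume that $\CE$ is (\ref{adm}) with $M_i=\CO_{x_i}$. Let $o$ be the class of a free orbit. Primes will refer to the class $v-o$; note that $v-o+[R]$ is balanced. Put $V=\RG(P_C,\CE)$ and $V'=\RG(P'_C,\CE')$. Choose $\eta\in C\cap X^\circ$ outside the orbits of the $x_i$.

Let $Q$ parametrise a point of $P_C$, a point $(T,y,\iota)$ of $\CS$ and an equivariant surjection $F\to T$. There are projective morphisms
$$p:Q\to P_C\times X,\qquad p':Q\to P'_C\times X,$$
the second given by $E'=\ker(E\to T)$. Let $\mathcal K$ be the direct image of $p'^*\CE'$ on $X$. We compute it in two ways.

{\it First way.} Through $\iota$, the extension $E$ of $T$ by $E'$ gives a line in $\Ext^1(\CO_y,E')$, because $E$ is torsion-free. So $p'$ factors through $\PP(\RHom(\CO_y,E')[1])$, and $Q$ is isomorphic to this space over $X^\circ$. We obtain a map $\CO_{\CZ'}\to\R p'_*\CO_Q$, which is an isomorphism over $X^\circ$; here $\CZ'$ is the universal subscheme. The cone of $\CO_C\to\CO_{\CZ'}$ is $\FF'\otimes W^{-1}(-C)[1]$. Each $\CE'\otimes\FF'_y$ has weight $1<e(W,v)+1=e(W,v-o)$, so it has no cohomology. Thus there is a map
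\begin{equation}\label{first}
V'\otimes\CO_C\to\mathcal K,
\end{equation}
which is an isomorphism over $X^\circ$.

{\it Second way.} The space $Q$ is open in the total space of $\RHom_G(F,T)$ over $P_C\times\CS$. Hence $p$ is quasi-smooth of relative dimension $-1$, with relative canonical bundle
$$\omega_p=\det\RHom_G(F,T)^{-1}\otimes\omega_{\CS/X}.$$
Since $A$ comes from $X/G$, we have $\det H^0(T(A))\otimes\det H^0(T)^{-1}\simeq y^*\CO(nA)$. Therefore
\begin{equation}\label{ratio}
\ell_R'\simeq\ell_R\otimes y^*\CO(nA)\otimes\det\RHom_G(F\oplus R,T)\otimes\omega_p\otimes\omega_{\CS/X}^{-1}.
\end{equation}
Let $C_R$ be the divisor of $R$. We claim that
\begin{equation}\label{bal}
\det\RHom_G(F\oplus R,T)\simeq y^*\CO(-C-C_R).
\end{equation}
As $[F]=[I_Z\otimes W(C)]-[W]$, this can be checked on the smooth stack $\mathcal H\times\CS$. Represent $[F]+[R]$ by a difference $E_0-E_1$ of $G$-bundles on $\mathcal H\times X$. Over $X^\circ$ we have $\Hom_G(E_i,T)=E_{i,y}^\vee\otimes T_y$, which gives (\ref{bal}) there. Because the class is balanced, the fibres of $E_0$ and $E_1$ at any fixed point are isomorphic representations. So $E_0\simeq E_1$ equivariantly, locally on $\mathcal H\times X/G$. Such an isomorphism trivialises both sides of (\ref{bal}), compatibly with their identification over $X^\circ$. The identification therefore extends, which proves the claim.

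Put $M=\CO(nA+H_0-C_R)$. Combine (\ref{ratio}) and (\ref{bal}) with the maps $\FF'_{x_i}\to\FF_{x_i}$ and a section of $\mathfrak a(H_0)$ not vanishing at $\eta$. We get a map $p'^*\CE'\to p^*(\CE\boxtimes M(-C))\otimes\omega_p$, which is an isomorphism for $y$ near $\eta$. Duality gives a trace $\R p_*\omega_p=(\R p_*\CO_Q)^\vee[1]\to\CO[1]$, and hence a map
\begin{equation}\label{second}
\mathcal K\to V\otimes M(-C)[1].
\end{equation}
Over $X^\circ$ we have $Q=\PP(\RHom(F,\CO_y))$ and so $\R p_*\CO_Q=\CO_C$. Near $\eta$, therefore, $\mathcal K\simeq V\otimes M|_C$ and (\ref{second}) is the boundary map.

{\it Conclusion.} Split $V$ and $V'$ into their cohomology groups. The composite of (\ref{first}) and (\ref{second}) has a component in
$$\Hom(H^iV',H^iV)\otimes\Ext^1(\CO_C,M(-C))=\Hom(H^iV',H^iV)\otimes H^0(C,M|_C).$$
Near $\eta$ this component is an isomorphism $H^iV'\otimes\CO_C\to H^iV\otimes M|_C$. But $M|_C$ is a subsheaf of $\CO_{C+C_R}(nA+H_0)$, which has no sections by (a). Hence $H^iV=0$ for all $i$.
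\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
Let $w\le0$ and let $C$ be in the image of $f$. We show that the fibre of $\R f_*\CE$ at $C$ vanishes. Let $W'$ be a high power of the pull-back of an ample bundle on $X/G$, twisted by a character. If $C$ is not supported in $X^G$, then $e(W',v)>0$ and Lemmata \ref{change} and \ref{hecke} apply.

Suppose that $C$ is supported in $X^G$, and write $F=\bigoplus F_B$ along the disjoint fixed curves. Let $\nu$ be the conormal character of $B$ and let $l_\kappa$ be the multiplicity of a character $\kappa$ in $F$ at the generic point of $B$. The $l_\kappa$ depend only on $C$ and $v$. Indeed their sum is the multiplicity of $B$ in $C$, and $l_\kappa-l_{\kappa/\nu}=\chi_G(v,\CO_x\otimes\kappa)$ for $x\in B$. Since $v+[R]$ is balanced,
$$w=r+(D_0-A)\cdot C+\sum_B\chi_G(F_B,F_B).$$
If $\sum l_\kappa=1$, then $F_B$ is a line bundle on $B$ and $\chi_G(F_B,F_B)=1-g(B)$. If the $l_\kappa$ are all equal, then $F_B$ is an induced class up to classes of points of $B$, and $\chi_G(F_B,F_B)=-c_1(F_B)^2/n\ge0$. If every $B\subset C$ were of one of these two kinds, (b) would give $w>0$.

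So for some $B$ the $l_\kappa$ are not all equal and have sum at least $2$. For a point of $P(W',v)$, the sheaf $F$ is a uniserial module at the generic point of $B$. The character of its socle is that of $W'\otimes\nu^{-1}$. At most one socle character is compatible with our $l_\kappa$, and if there is one, then at least two characters occur. We may therefore choose $W'$ so that its socle character $\kappa$ is incompatible but has $l_\kappa>0$. The latter condition gives $e(W',v)>0$, by Serre duality. The former says that $P(W',v)$ has empty fibre over $C$. Lemma \ref{change} concludes the proof.
\end{proof}

\section{An interpolation determinant}\label{secint}

Fix a non-trivial character $\theta$ of $G$. Let $\Lambda\subset\Z^G$ be the lattice of vectors with sum $0$, with the standard norm. For $\xi\in\Lambda$ put $\xi^{(a)}=\sum_g\theta(g)^a\xi_g$. Let
$$\Sigma=\{1,\dots,\lfloor n/2\rfloor\}\cup\{n-1\}.$$
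The only way to write $n$ as a sum of two elements of $\Sigma$ is $1+(n-1)$. Let $\Lambda_\varrho$ be the set of lattice vectors of length at most $\varrho$, and let $s$ be its cardinality.

\begin{lemma}\label{interp}
There are monomials $m_1,\dots,m_s$ in the $\xi^{(a)}$, $a\in\Sigma$, of degree $O(\varrho^{2-1/n})$, which form a basis of the functions on $\Lambda_\varrho$.
\end{lemma}
\begin{proof}
Suppose that the monomials of degree at most $\delta$ do not span. Then there is a non-zero Laurent polynomial $\sum_{\xi\in\Lambda_\varrho}c_\xi x^\xi$ on the torus $\Hom(\Lambda,\mathbb G_m)$, which vanishes at $1$ to order greater than $\delta$ along the subspace $\mathfrak w\subset\Hom(\Lambda,\C)$ spanned by our forms. Philippon's zero estimate \cite[Th.~2.1]{Ph} provides a quotient torus of dimension $d\ge1$ such that $\delta^t=O(\varrho^d)$. Here $t$ is the dimension of the image $\mathfrak v$ of $\mathfrak w$ in its Lie algebra, and the constant depends only on $n$.

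This Lie algebra is $\Hom(U,\C)$ for a sublattice $U$ of rank $d$, and it equals $\mathfrak v+\bar{\mathfrak v}$. The intersection $\mathfrak v\cap\bar{\mathfrak v}$ contains $\xi^{(1)}|_U$, which is non-zero because $n$ is prime. So $d\le2t-1$ and $\delta=O(\varrho^{2-1/t})$, with $t<n$.
\end{proof}

For $\xi_1,\dots,\xi_s\in\Lambda$, put
$$\Phi=\det\big(m_j(\xi_i)\big)^2,\qquad\mu=\frac12\sum_{\xi\in\Lambda_\varrho}|\xi|^2.$$
If $\Phi\ne0$, the $\xi_i$ are distinct, so $\frac12\sum|\xi_i|^2\ge\mu$. Equality holds exactly when they enumerate $\Lambda_\varrho$, and $\Phi$ takes the same non-zero value on all such tuples.

Say that $\xi_i^{(a)}$ has {\it type} $a$. All the monomials of $\Phi$ have the same list of types $a_1,\dots,a_b\in\Sigma$. Put $r=a_1+\dots+a_b$. Then $r=O(s\varrho^{2-1/n})$, whereas $\mu$ has the order of $s\varrho^2$. Thus
\begin{equation}\label{small}
r=o(\mu)\qquad(\varrho\to\infty).
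\end{equation}

\section{The fixed point formula and the Albanese kernel}\label{secproof}

We use the following facts. The group $T(X)$ is a birational invariant and is uniquely divisible \cite{Ro}. A correspondence acting as zero on $T(X)$ is zero on the motive $t_2(X)$ \cite[\S7.4]{KMP}. A summand of a sum of Tate twists of motives of abelian varieties is zero if its cohomology is zero \cite{Ki}.

It suffices to prove Theorem \ref{main} in prime order. Indeed, if a power of prime order acts trivially on $T(X)$, then $T(X)$ is the Albanese kernel of the minimal resolution of the quotient by that power. On this resolution the automorphism is symplectic and has smaller order.

So let the group $G$ of section \ref{secmod} be symplectic. Suppose, for a contradiction, that for some $\theta\ne1$ the space
$$T^\theta=\{z\in T(X)\otimes\C:\ g^*z=\theta(g)z\}$$
is non-zero. Take $\varrho$ large, and let $m$ be the integer for which $\chi((m-1)H)\le\mu<\chi(mH)$. Then $\mu$ has the order of $m^2$, and $\chi(D_0)-\mu=O(m)$. Let $X$ be the blow-up of $X_0$ in $2s$ free orbits, and choose an exceptional curve $L_i$ over each. A {\it test class of type $a$} is a linear combination of the divisors
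$$\alpha_{i,a}=\sum_g\theta(g)^a\,g(L_i)\qquad(1\le i\le2s).$$

{\bf The fixed locus.} Let $W=\Ind\,\CO_X$. Let $v$ be the class of $\Ind(I_Z(D_0)-\CO_X)$, where $Z$ has length $k_0$, so large that $k_0\ge\mu$ and $e(W,v)>r$. Let $|\beta|$ be the projective space of invariant sections of $\CO(\beta)$. By (c), it is the fibre of $\Div$ over the point $\beta$ of the derived Picard scheme $\Pic_G$ of $G$-line bundles. Put $P=f^{-1}|\beta|$.

The space $P$ is quasi-smooth, because the trace $\Ext^2(F,E)\to H^2(\CO_X)$ is onto. Indeed, by duality it is enough to see that no non-zero $2$-form annihilates $F$. Such a form would make $nK_X-\beta$ effective, contrary to (c).

Let the generator of $\mu_n$ act by $\theta(g)$ on the summand of $W$ indexed by $g$. This commutes with $G$ up to scalars, so $\mu_n$ acts on $P$ over $|\beta|$. The sheaf $\FF$ is $\mu_n$-equivariant once its $G$-structure is forgotten. The fixed points are the graded sheaves $E=\Ind\,E_0$, with $\CO_X\subset E_0=I_Z(D)$. Writing $F_0=E_0/\CO_X$, we have
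\begin{equation}\label{normal}
N=\bigoplus_{g\ne1}\RHom(F_0,g^*E_0)[1],
\end{equation}
where the summand indexed by $g$ has eigenvalue $\theta(g)$.

The bundle $\CO(D)$ lies in the fibre over $\beta$ of the norm $\Pic(X)\to\Pic_G$. On tangent complexes the norm is surjective on $H^1(\CO_X)$, and it is bijective on $H^2(\CO_X)$ {\it because $G$ is symplectic}. The fibre is therefore smooth. Its components $J$ are translates of an abelian variety, whose dimension we call $q$. Choose a point $D$ in each component; sums over $D$ will run through these points. Let $\CD$ be a Poincar\'e bundle on $J\times X$. We normalise it so that $c_1(\CD)=D+\CP$, with the cohomology class of $\CP$ in $H^1(J)\otimes H^1(X)$.

The class $\xi=D-D_0$ is orthogonal to the invariant classes. Hence $\chi(D)=\chi(D_0)+\xi^2/2$, and $Z$ has length $k=k_0+\xi^2/2$. By the Hodge index theorem, only finitely many $D$ occur. By (c) we have $H^2(\CO(D))=0$, so $S_D=\PP(\RG(\CD))$ is quasi-smooth, of virtual dimension $\chi(D)-1+q$. The part of $P^\mu$ over $J$ is the zero locus in $X^{[k]}\times S_D$ of a section of the tautological bundle $\CD^{[k]}(1)$. Its virtual class pushes forward to
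\begin{equation}\label{virt}
c_k(\CD^{[k]}(1))\cap\big([X^{[k]}]\times[S_D]^\vir\big).
\end{equation}

{\bf The relation.} Put $j=\chi(D_0)-\mu-1+q\ge0$. On $P\times X^b$ consider the equivariant class
$$\ell_0\cdot(1-\CO_{|\beta|}(-1))^j\cdot\psi^{a_1}(\FF)\boxtimes\dots\boxtimes\psi^{a_b}(\FF).$$
The Adams operation $\psi^a(\FF)$ is a linear combination of Schur functors, which are summands of $\FF^{\otimes a}$. So this class is a combination of equivariant complexes whose fibres over $X^b$ are admissible of weight $r-A\cdot\beta$, up to twists from $|\beta|$. By Theorem \ref{van}, their direct images on $X^b$ are zero as complexes. Their equivariant Chern characters are thus zero too. Theorem \ref{LRR} now gives
\begin{equation}\label{rel}
\sum_D\Gamma_D=0\qquad\text{in }\CH^\bullet(X^b),
\end{equation}
where $\Gamma_D$ is the contribution of the fixed points over $J$. If $-\xi^2/2>\mu$, then $j$ exceeds the virtual dimension of $S_D$ and $\Gamma_D=0$. We discard these $D$.

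Let $\pi_a=\frac1n\sum_g\theta(g)^ag^*$. Since $\ch_\mu(\psi^a\FF)=n\,\pi_a\ch(\psi^aF_0)$, the class $\Gamma_D$ is fixed by $\pi_{a_1}\otimes\dots\otimes\pi_{a_b}$. It is also symmetric in the factors of equal type.

A {\it block} on a non-empty set $I\subset\{1,\dots,b\}$ is the direct image of a class $\tau$ on $J\times X$ under a map $x\mapsto(g_ix)_{i\in I}$, where $\tau$ is a product of classes $g^*D$, classes $g^*\CP$, invariant divisors and zero-cycles of $X$. The block is {\it simple} if $|I|=2$ and $\tau=1$, or if $|I|=1$ and $\tau=g^*D$. A {\it diagram} is the direct image on $X^b$ of the product of a class $\gamma\in\CH^\bullet(J)$ with blocks on the parts of a partition of $\{1,\dots,b\}$.

\begin{lemma}\label{diag}
The class $\Gamma_D$ is a linear combination of diagrams.
\end{lemma}
\begin{proof}
By (\ref{normal}), (\ref{virt}) and Riemann-Roch, $\Gamma_D$ is a sum of direct images of classes on spaces $X^{[k]}\times S_D\times X^{b+l}$. These classes are polynomials in $\ch(\CO_\CZ)$ and $c_1(\CD)$, taken at the points $gx_i$, in $A$ and the Chern classes of the factors $X$, and in classes from $S_D$. Let us also allow the graphs $\{x_i=gx_{i'}\}$.

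Following \cite{EGL}, pull back to the nested Hilbert scheme $X^{[k-1,k]}$. It has degree $k$ over $X^{[k]}$ and is the projectivisation of the universal ideal on $X^{[k-1]}\times X$. On it $[\CO_{\CZ_k}]=[\CO_{\CZ_{k-1}}]+[\CO(1)\otimes\CO_\Delta]$, and the powers of $c_1(\CO(1))$ push forward to Segre classes of the ideal. These identities hold in Chow groups. They lead to an expression of the same kind with $(k-1,l+1)$ in place of $(k,l)$.

When $k=0$, the graphs in a monomial divide the factors into connected sets. A spanning tree identifies the factors of each set with one copy of $X$, and each further graph contributes a zero-cycle. The sets containing none of the first $b$ factors, and the classes from $S_D$, are absorbed in $\gamma$.
\end{proof}

A {\it matching} is a set $M$ of disjoint pairs $\{i,i'\}\subset\{1,\dots,b\}$ with $a_i+a_{i'}=n$. The projector $\bigotimes\pi_{a_i}$ sends a diagram all of whose blocks are simple to a multiple of
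$$\prod_{\{i,i'\}\in M}(\pi_{a_i}\otimes\pi_{a_{i'}})\Delta_X\times\prod_{i\text{ unmatched}}\pi_{a_i}D$$
for some matching $M$. Fix an expansion of $\Gamma_D$ in diagrams and average it over the permutations which preserve types. The total coefficient with which the simple diagrams give the above class then depends only on $|M|$. Call it $c_{|M|}(D)$.

Let $\alpha_i$ be test classes of types $a_i$. They are orthogonal to invariant divisors, and their products with the $g^*\CP$ vanish in cohomology. So a block which is not simple gives zero in $H^\bullet(J)$ when paired with test classes. Consequently
\begin{equation}\label{wick}
\int\Gamma_D\cdot(\alpha_1\times\dots\times\alpha_b)=\sum_Mt_D(M),
\end{equation}
where
$$t_D(M)=c_{|M|}(D)\prod_{\{i,i'\}\in M}\alpha_i\cdot\alpha_{i'}\prod_{i\text{ unmatched}}D\cdot\alpha_i.$$
The assumption $T^\theta\ne0$ enters only in the next statement.

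\begin{prop}\label{key}
For all test classes $\alpha_i$ of types $a_i$, we have $\sum_Dc_0(D)\prod_iD\cdot\alpha_i=0$.
\end{prop}
\begin{proof}
By inclusion-exclusion, it suffices to show that $\sum_D\sum_{M\supset M_0}t_D(M)=0$ for every matching $M_0$. For $M_0=\emptyset$ this follows from (\ref{rel}) and (\ref{wick}). Otherwise write $M_0=\{\{i_1,i'_1\},\dots,\{i_l,i'_l\}\}$, where the $i_h$ have type $1$ and the $i'_h$ have type $n-1$.

Let $\pi^{\rm tr}$ be a symmetric projector defining $t_2(X)$, let $e\in\C[G]$ be the idempotent which cuts out $T^\theta$, and put $\varpi=e\circ\pi^{\rm tr}\circ e$. Then $\varpi$ is the identity on $T^\theta$, and so is its transpose if $n=2$. It is homologically trivial, since $G$ acts trivially on transcendental cohomology.

We turn (\ref{rel}) into a correspondence from the factor $i_1$ (the input) to the factor $i'_l$ (the output). Multiply by $\varpi$ on the factors $(i'_h,i_{h+1})$ for $1\le h<l$, and by $\alpha_i$ on the factors outside $M_0$. Then integrate out all factors except the input and the output. For a given diagram, consider the graph whose vertices are the blocks and whose edges are the copies of $\varpi$.

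If the input and the output lie in different components of the graph, the correspondence factors through a sum of Tate twists of the motive of $J$.

Suppose that they lie in the same component, and apply the correspondence to $z\in T^\theta$. Multiplying $z$ by the edges of a spanning tree gives a zero-cycle on the product of the copies of $X$ indexed by the vertices of the component. A further edge, a test class, or a class of positive codimension from $X$ in some $\tau$ kills this cycle. A factor $g^*\CP$ restricts to numerically trivial classes on $J$, and so also gives zero. Thus the component must be a tree with all $\tau=1$. A leaf containing neither input nor output gives zero, because $\varpi$ and its transpose send points to cycles of degree $0$. The component is therefore a path of simple blocks from input to output.

The other components now enter only through their classes in $H^\bullet(J)$. These vanish if the component has an edge, or if it is a block which is not simple. So the surviving diagrams are simple, and they match the indices of $M_0$ among themselves into a single path. Let $N_0>0$ be the number of ways of doing this. We have shown that
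$$N_0\,t\,z+\Theta_*z=0\qquad\text{for all }z\in T^\theta,$$
where $\Theta$ factors through Tate twists of motives of abelian varieties and
$$t=\sum_D\sum_{M\supset M_0}c_{|M|}(D)\prod_{\{i,i'\}\in M\setminus M_0}\alpha_i\cdot\alpha_{i'}\prod_{i\text{ unmatched}}D\cdot\alpha_i.$$
If $t\ne0$, the identity of the motive $e\,t_2(X)$ factors in the same way. This motive has no cohomology, so it is zero, which contradicts $T^\theta\ne0$. Hence $t=0$. Multiplying by $\prod_{M_0}\alpha_i\cdot\alpha_{i'}$ gives the required identity.
\end{proof}

Put $\xi_i=(D\cdot g(L_i))_g\in\Lambda$, so that $D\cdot\alpha_{i,a}=\xi_i^{(a)}$. Applying Proposition \ref{key} to the monomials of $\Phi$, we get
\begin{equation}\label{final}
\sum_Dc_0(D)\,\Phi(\xi_1,\dots,\xi_s)=0.
\end{equation}
By the Hodge index theorem, $\sum_{i\le s}|\xi_i|^2\le-\xi^2\le2\mu$. So $\Phi$ is non-zero exactly when $\xi_1,\dots,\xi_s$ enumerate $\Lambda_\varrho$ and $\xi$ is numerically a combination of the exceptional curves over the first $s$ orbits. Call such a $D$ {\it extremal}. Extremal divisors exist, since $g(L_i)-L_i$ has trivial norm, and $\Phi$ takes the same value on all of them. The next lemma thus contradicts (\ref{final}) and completes the proof of Theorem \ref{main}.

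\begin{lemma}
For $\varrho$ large, the $c_0(D)$ with $D$ extremal are positive multiples of one non-zero complex number.
\end{lemma}
\begin{proof}
We compute the left side of (\ref{wick}), omitting non-zero factors which are independent of the extremal $D$ and of the $\alpha_i$. The eigenvalue of $\mu_n$ on $\ell_0$ is such a factor, since $A\cdot D=A\cdot D_0$.

Here $j$ is the virtual dimension of $S_D$. The hyperplane class of $|\beta|$ is numerically $n\,c_1(\CO(1))$ on $S_D$. Its $j$-th power therefore cuts $[S_D]^\vir$ down to a zero-cycle of degree $n^j\epsilon_D$, where $\epsilon_D=\int_Jc_q(-\RG(\CD))$. By Riemann-Roch,
$$\epsilon_D=\frac{m^q}{q!}\int_J\Big(-\frac12\int_X\CP^2H\Big)^q+O(m^{q-1}).$$
The class in brackets is ample, and the estimate depends only on $X_0$. So $\epsilon_D>0$ for $\varrho$ large.

What remains is an integral over $X^{[k]}$ against $c_k(\CO(D)^{[k]})$, for a fixed line bundle $\CO(D)$. Let $p_a$ be the arithmetic genus of $D$. The degree zero part of $\ch_\mu(\Lambda_{-1}N^\vee)^{-1}$ is $n^{-(k+1-p_a)}u_D$, where
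$$u_D=\prod_{g\ne1}(1-\theta(g)^{-1})^{-D\cdot g^*D}.$$
This number is positive, as one sees by pairing $g$ with $g^{-1}$. After division by the degree zero part, the integral is a polynomial in the class of $D$, for fixed $k$. To find this polynomial we may take for $D$ a general very ample curve. The integral is then taken over $\Sym^kD$.

On $\Sym^kD\times D$ we have $F_0=\CO_D(D)(-\CZ)$. Let $h$ be the class of $\CZ$ restricted to $\Sym^kD\times\{\rm pt\}$. The complex $\RHom(F_0,\CO_X)[1]=\RG(\CO(\CZ))$ has rank $k+1-p_a$ and has the same Chern classes as the tangent bundle of $\Sym^kD$. The complexes $\RHom(F_0,g^*F_0)$ have constant Chern character in cohomology. For $g\ne1$ this is because they are built from the lines $F_{0,x}^{-1}\otimes F_{0,gx}$ at finitely many points $x$. The Todd class and the normal bundle together thus contribute
$$u_D\prod_x\frac{x}{1-e^{-nx}},$$
where $x$ runs through the virtual Chern roots of $\RG(\CO(\CZ))$. Furthermore
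$$c_1(\ell_0)=n(A\cdot D)h,\qquad\int_X\ch(\psi^aF_0)\,\alpha=a\,(D\cdot\alpha)\,e^{-ah}.$$
Put $d=A\cdot D-r/n$. Rescaling by $n$ in degree $k$, we find that the integral is
$$u_D\,n^{p_a-1}\prod_iD\cdot\alpha_i\int_{\Sym^kD}\Td\cdot e^{dh}=u_D\,n^{p_a-1}\binom{d-p_a+k}{k}\prod_iD\cdot\alpha_i.$$
The last equality is the formula for the Euler characteristic of the symmetric power of a line bundle of degree $d$, read as a polynomial identity in $d$.

Return to an extremal $D$. Choose a monomial of $\Phi$ which does not vanish at $D$, and replace each of its test classes $\alpha_{i,a}$ by $\alpha_{i,a}+\sqrt{-1}\,\alpha_{s+i,a}$. The products with $D$ are unchanged and all mutual products become zero. So only $M=\emptyset$ survives in (\ref{wick}), and up to the omitted factor
$$c_0(D)=\epsilon_D\,u_D\,n^{p_a-1}\binom{d-p_a+k}{k}.$$
Finally, $p_a=\chi(D_0)-\mu-\chi(\CO_X)+K_X\cdot D_0+1=O(m)$, while $d=m^2A_1\cdot H-o(m^2)$ by (\ref{small}). Hence $d>p_a$ for $\varrho$ large, and the binomial coefficient is positive.
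\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) We have $H^0(Y,K_Y)=H^0(X,K_X)^G$, so every element of $G$ is symplectic. Thus $G$ acts trivially on $T(X)$, and hence on $t_2(X)$. The invariant parts are $T(Y)$ and $t_2(Y)$.

(2) The automorphism $\sigma$ has finite order $N$, so Theorem \ref{main} applies. If $\sigma$ fixes the $1$-forms, then $\sigma_*-1$ maps $\CH_0(X)_0$ into $T(X)$ and kills $T(X)$. Hence $N(\sigma_*-1)=\sigma_*^N-1=0$, and $T(X)$ has no torsion.
\end{proof}

\section{Examples}\label{secex}

{\bf Canonical maps.} Suppose that the canonical map of $X$ is generically finite, and let $Y$ be a resolution of its image. Beauville \cite{Be} showed that either $p_g(Y)=0$ or $p_g(Y)=p_g(X)$. In the second case, if the map is birationally Galois, Corollary \ref{cor} gives $t_2(X)\simeq t_2(Y)$.

{\bf Covers of K3 surfaces.} If $p_g(X)=1$ and $X$ is birationally a Galois cover of a K3 surface $Y$, then $t_2(X)\simeq t_2(Y)$. In particular the motive of $X$ is finite-dimensional in the sense of \cite{Ki} if and only if that of $Y$ is.

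{\bf Numerically trivial automorphisms.} An automorphism of a surface of general type which acts trivially on rational cohomology acts trivially on the integral group $\CH_0(X)_0$.

\end{document}
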